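\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\title{\bf Twisted differentials and the realization problem for Lie foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the roots of a solvable Lie foliation on a closed manifold obey an arithmetic constraint, with no hypothesis on the leaves or on the fundamental group. It follows that some three-dimensional Lie algebras are not the structure algebra of any Riemannian foliation on a closed manifold. We also exhibit a dense subgroup of the affine group whose pseudogroup is compactly generated but not realizable, which answers Haefliger's question negatively for Lie foliations. We give examples and show that tautness of solvable Lie foliations is invariant under deformations.
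\end{abstract}

\section{Introduction and Results}

\par Let $M$ be a smooth, closed, connected manifold and let $\g$ be a real Lie algebra with simply connected group $G$. A \emph{Lie $\g$-foliation} on $M$ is the kernel of a $\g$-valued one-form $\omega$ that is surjective at every point and satisfies $d\omega+\frac12[\omega,\omega]=0$ \cite{Fe}. On the universal cover, $\omega$ is the pullback of the Maurer--Cartan form by a submersion to $G$, equivariant under a homomorphism $h:\pi_1M\to G$. The image $\Gamma$ of $h$ is the \emph{holonomy group}. These foliations are the building blocks of Molino's theory \cite{Mo}. When a Riemannian foliation on a closed manifold is lifted to its transverse frame bundle, each leaf closure carries a Lie $\g$-foliation, and $\g$ is called the \emph{structure algebra}.

\par The realization problem asks which $\g$ and which $\Gamma$ occur (see \cite{Ha1}, \cite{Gh}, \cite{GR}). Haefliger \cite{Ha2}, \cite{Ha3} observed that the holonomy pseudogroup of a foliation on a closed manifold is \emph{compactly generated}. For a dense subgroup $\Gamma$ acting on $G$ by left translations, this means the following. There are a nonempty, relatively compact open set $U\subset G$ and a finite set $F\subset\Gamma$ such that any two points of $U$ in the same orbit are joined by a chain of points of $U$, each obtained from the previous one by an element of $F$. Two basic questions are then:
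\begin{itemize}
\item[(A)] Is every Lie algebra the structure algebra of a Riemannian foliation on a closed manifold?
\item[(B)] If a dense subgroup of a Lie group has a compactly generated pseudogroup, is this the holonomy pseudogroup of a foliation on a closed manifold?
\end{itemize}

\par Both answers are positive in the nilpotent case \cite{Ha1}. The closest earlier work on the solvable case is that of Meigniez \cite{Me1}. He related compact generation to arithmetic properties of the eigenvalues of ${\rm Ad}\,\Gamma$, and he realized by surgery many groups containing a uniform polycyclic subgroup, including groups with transcendental eigenvalues. He later found a compactly generated pseudogroup of the line that is not realizable \cite{Me2}, but that pseudogroup is not Riemannian. Algebraicity theorems are known under extra hypotheses: for one-dimensional leaves \cite{Ca}, \cite{GR}, and for polycyclic fundamental group or leaves of polynomial growth \cite{No1}. As far as we know, (A) and (B) have remained open.

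\par We work with twisted differentials, which also appear in the note \cite{HR} of Habib and Richardson. They show that a change of bundle-like metric changes the basic Dirac operator only by conjugation with a positive function. On forms, their operator is built from the twisted differential $d-\frac12\kappa_b\wedge$, where $\kappa_b$ is the basic component of the mean curvature. For any closed complex one-form $\theta$ on $M$, put
\[
d_\theta=d+\theta\wedge,\qquad D_\theta=d_\theta+d_\theta^*,
\]
acting on all complex forms, and let $H_\theta$ be the cohomology of $d_\theta$. The standard conjugation identity reads
\begin{equation}\label{conj}
e^{-f}\,d_\theta\, e^{f}=d_{\theta+df}.
\end{equation}
We use it twice. First, it makes $H_\theta$ a function on an algebraic torus that depends only on $M$. Second, a flow transverse to the leaves changes $\theta$ by an exact form, so after conjugation it acts on the twisted complex. We compare this action with a lower bound for $D_\theta$.

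\par A \emph{character} of $\g$ is a linear map $\chi:\g\to\C$ that vanishes on $[\g,\g]$. We also write $\chi$ for the closed form $\chi\circ\omega$. If $\g$ is solvable, its \emph{roots} are the characters on the diagonal of a triangular form of the adjoint representation on $\g_\C$. The numbers $\exp\int_\gamma\chi$, with $\chi$ a root, are the eigenvalues of ${\rm Ad}\,h(\gamma)$. We prove

\begin{thm}\label{main}
Let $M$ be a closed connected manifold. There is a subgroup $\Lambda\subset H_1(M,\Z)$ such that the following holds for every solvable Lie algebra $\g$ and every Lie $\g$-foliation on $M$.
\begin{itemize}
\item[(i)] Every nonzero real character of $\g$ has a nonzero period on $\Lambda$.
\item[(ii)] For every root $\chi$ and every $\gamma\in\Lambda$, the number $|\exp\int_\gamma\chi|$ is algebraic. If no nonzero root of $\g$ is purely imaginary, then $\exp\int_\gamma\chi$ itself is algebraic.
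\end{itemize}
\end{thm}

\par Note that $\Lambda$ does not depend on the foliation. Meigniez's examples show that one cannot take $\Lambda=H_1(M,\Z)$ in general. The theorem gives a negative answer to (A), already in dimension three.

\begin{pro}\label{alg}
Let $A$ be a real $2\times2$ matrix whose eigenvalues $\mu_1,\mu_2$ have nonzero real parts. Suppose that $\R\ltimes_A\R^2$ is the structure algebra of a Riemannian foliation on a closed manifold, or the model of a Lie foliation on a closed manifold. Then $e^{t\mu_1}$ and $e^{t\mu_2}$ are both algebraic for some real $t\neq0$. In particular, only countably many ratios $\mu_2/\mu_1$ occur, and the Lie algebra
\begin{equation}\label{fib}
[T,X]=Y,\qquad [T,Y]=X+Y,\qquad [X,Y]=0
\end{equation}
does not occur.
\end{pro}

\par It also gives a negative answer to (B), in codimension two. Let $GA$ be the group of orientation-preserving affine maps of the line.

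\begin{pro}\label{psg}
Let $\rho\in(0,\frac12)$ be transcendental, and let $\Gamma\subset GA$ be generated by
\[
x\mapsto x+1,\qquad x\mapsto\rho x,\qquad x\mapsto(1-\rho)x .
\]
Then $\Gamma$ is dense and its pseudogroup on $GA$ is compactly generated. This pseudogroup is not equivalent to the holonomy pseudogroup of any smooth foliation on a closed manifold.
\end{pro}

As an abstract group, $\Gamma$ is Baumslag's finitely presented metabelian group \cite{Bau}. An application to the mean curvature class is given in Section \ref{mean}.

\section{Proof of Theorem \ref{main}}

\par We may assume that $M$ is oriented. Otherwise we work on the orientation cover and take the image of its subgroup $\Lambda$. Fix a Riemannian metric, and let $\|\cdot\|$ be the $L^2$-norm. We have the Leibniz rule
\[
d_{\theta+\theta'}(u\wedge v)=d_\theta u\wedge v+(-1)^{\deg u}u\wedge d_{\theta'}v ,
\]
and by Poincar\'e duality $\int_M u\wedge v$ is a perfect pairing between $H_\theta$ and $H_{-\theta}$.

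\par Let $H$ be $H_1(M,\Z)$ modulo torsion, and let $\T={\rm Hom}(H,\C^*)$. Every point of $\T$ has the form $e^\theta:\gamma\mapsto\exp\int_\gamma\theta$. Identity \eqref{conj} holds with $e^f$ replaced by any nowhere vanishing complex function, so $H_\theta$ depends only on $e^\theta$. It is the cohomology of a rank one local system. A triangulation of $M$ computes it by a finite complex whose matrices have entries in $\Z[H]$. Hence
\[
\V=\{e^\theta\in\T : H_\theta\neq0\}
\]
is a Zariski closed subset of $\T$ defined over $\Q$, and it contains $1$. These jump loci, and their relation to nowhere vanishing closed forms, are classical (see \cite{DF}, \cite{Fa}, \cite{PS}). The first lemma is a form of Witten's estimate \cite{Wi}.

\begin{lem}\label{van}
Let $Y$ be a real vector field on $M$. There is $C>0$ with the following property. If $\theta$ is closed and ${\rm Re}\,\theta(Y)\geq\mu>C$ everywhere, then $H_\theta=0$, and every $d_\theta$-closed form $f$ equals $d_\theta u$ for a smooth form $u$ with $\|u\|\leq C\|f\|/(\mu-C)$.
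\end{lem}

\noindent{\bf Proof.} We have $d_\theta\iota_Y+\iota_Yd_\theta=\mathcal{L}_Y+\theta(Y)$, and $\mathcal{L}_Y+\mathcal{L}_Y^*$ is a bundle map. So, with $C$ independent of $\theta$,
\[
(\mu-C)\|u\|^2\leq{\rm Re}\,\big(\langle\iota_Yu,d_\theta^*u\rangle+\langle d_\theta u,\iota_Y^*u\rangle\big)\leq C\|u\|\,\|D_\theta u\| .
\]
Thus $D_\theta$ has no kernel, and $H_\theta=0$ by Hodge theory. The coexact primitive $u$ of $f$ satisfies $D_\theta u=f$, which gives the bound.
\hfill$\square$\\

\par The next lemma is the main step. The recursions in its proof are of the kind that define Massey products in Novikov theory \cite{Fa}.

\begin{lem}\label{shift}
Let $\chi,\alpha$ be complex one-forms and $X,Y$ real vector fields on $M$ with
\[
d\chi=0,\qquad d_\chi\alpha=0,\qquad \chi(X)=0,\qquad \alpha(X)=1,\qquad {\rm Re}\,\chi(Y)=1 .
\]
If $\psi$ is closed and $H_\psi\neq0$, then $H_{\psi+a\chi}\neq0$ for some integer $a\neq0$.
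\end{lem}

\noindent{\bf Proof.} Suppose not. By duality,
\begin{equation}\label{hyp}
H_{\psi}\neq0,\qquad H_{-\psi}\neq0,\qquad H_{\pm\psi+a\chi}=0\quad\text{for all }a\in\Z\setminus\{0\}.
\end{equation}

\par\emph{Step 1: a nonzero pairing.} Let $\epsilon=\pm1$ and let $b_0$ be a $d_{\epsilon\psi}$-closed form of pure degree. We try to solve
\begin{equation}\label{rec0}
d_{\epsilon\psi}b_j=-\epsilon\,\chi\wedge b_{j-1},\qquad j=1,2,\dots,
\end{equation}
always taking the coexact solution. At each stage the right side is $d_{\epsilon\psi}$-closed.

Suppose that this never fails, for either sign and any $b_0$. The coexact solution operator is bounded from $L^2$ to the Sobolev space $W^{1,2}$. So $b(z)=\sum z^jb_j$ converges in $W^{1,2}$ for small $z\in\C$, and $d_{\epsilon(\psi+z\chi)}b(z)=0$. It is smooth, because it solves the elliptic equation
\[
(d_{\epsilon(\psi+z\chi)}+d^*_{\epsilon\psi})\,b(z)=d^*_{\epsilon\psi}b_0 .
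\]
Start from two forms, one for each sign, whose pairing is nonzero. The pairing stays nonzero for small $z$, so $e^{\psi+z\chi}\in\V$ for small $z$. Since $\V$ is algebraic, this holds for all $z\in\C$. For large real $z$ this contradicts Lemma \ref{van}.

Hence there is a least $N\geq1$ such that $\chi\wedge b_{N-1}$ is not $d_{\epsilon\psi}$-exact for some $\epsilon$ and $b_0$. Condition \eqref{hyp} is symmetric in $\pm\psi$. After replacing $\psi$ by $-\psi$ and $b_j$ by $(-1)^jb_j$ if necessary, we may assume $\epsilon=1$. Choose a $d_{-\psi}$-closed form $c_0$ of complementary degree with $\int_M\chi\wedge b_{N-1}\wedge c_0=1$. By minimality of $N$, the recursion \eqref{rec0} with $\epsilon=-1$ extends it to $c_0,\dots,c_{N-1}$. Put
\[
\vartheta=\psi+z\chi,\qquad u_0=\sum_{j<N}z^jb_j,\qquad v_0=\sum_{j<N}z^jc_j .
\]
Then $d_\vartheta u_0=z^N\chi\wedge b_{N-1}$, and $d_{-\vartheta}v_0\equiv0$ modulo $z^N$. Differentiating the first identity in $z$ gives
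\[
\chi\wedge u_0+d_\vartheta(\partial_zu_0)=Nz^{N-1}\chi\wedge b_{N-1}.
\]
From now on all forms have coefficients in $R=\C[z]/(z^N)$. The norm of such a form, or of an element of $R$, is the sum of the norms of its coefficients. Multiplying the last identity by $v_0$ and integrating, we obtain
\begin{equation}\label{pair}
d_\vartheta u_0=0,\qquad d_{-\vartheta}v_0=0,\qquad \int_M\chi\wedge u_0\wedge v_0=Nz^{N-1}\neq0 .
\end{equation}

\par\emph{Step 2: two series of exponential type.} By \eqref{hyp} and Lemma \ref{van}, for every integer $a\geq1$ each $d_{\pm\psi+a\chi}$-closed form $f$ has a smooth primitive of norm at most $C_1\|f\|/a$. Here the finitely many small values of $a$ are absorbed into $C_1$. Solving successively for the coefficients of $1,z,\dots,z^{N-1}$, we get the same statement for $d_{\pm\vartheta+a\chi}$, with a larger constant independent of $a$. We can therefore define $u_a,v_a$ for $a\geq1$ by
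\begin{equation}\label{rec}
d_{\vartheta+a\chi}u_a=-\alpha\wedge u_{a-1},\qquad d_{-\vartheta+a\chi}v_a=\alpha\wedge v_{a-1}.
\end{equation}
Indeed, the right sides are closed by induction, since $d_\chi\alpha=0$ and $\alpha\wedge\alpha=0$. For some constant $K$ we have
\begin{equation}\label{type}
\|u_a\|,\ \|v_a\|\leq K^{a+1}/a!\qquad\text{for all }a\geq0 .
\end{equation}

By \eqref{rec} and the Leibniz rule, the form $w_a=\sum_{i+j=a}u_i\wedge v_j$ of degree $\dim M-1$ satisfies $dw_a+a\chi\wedge w_a=0$. Thus $\int_M\chi\wedge w_a=0$ for $a\geq1$. In terms of the formal power series $u=\sum s^au_a$ and $v=\sum s^av_a$, this and \eqref{pair} say that
\begin{equation}\label{const}
\int_M\chi\wedge u\wedge v=Nz^{N-1}.
\end{equation}
Put $P=d_\psi+s\alpha\wedge$ and $P'=d_{-\psi}-s\alpha\wedge$. Multiplying \eqref{pair} and \eqref{rec} by $\chi$ gives
\begin{equation}\label{closed}
P(\chi\wedge u)=0,\qquad \chi\wedge P'v=0 .
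\end{equation}

\par\emph{Step 3: the transverse flow.} Let $\Phi_t$ be the flow of $X$. Since $\mathcal{L}_X\chi=0$ and $\mathcal{L}_X\alpha=-\iota_X(\chi\wedge\alpha)=\chi$, we have
\[
\Phi_t^*\chi=\chi,\qquad \Phi_t^*\alpha=\alpha+t\chi,\qquad \Phi_t^*\psi=\psi+df_t,
\]
where $f_t=\int_0^t\psi(X)\circ\Phi_\tau\,d\tau$. By \eqref{conj}, the operator $U_t=e^{f_t}\Phi_t^*$ commutes with $d_\psi$. It also commutes with $\chi\wedge$, and it commutes with $\alpha\wedge$ on forms divisible by $\chi$. The operators $U_t$ form a group with generator $\mathcal{L}_X+\psi(X)$.

Let $\sigma_t=e^{st}U_t(\chi\wedge u)$, again a formal series in $s$. Then $P\sigma_t=0$ by \eqref{closed}. Because $\alpha(X)=1$,
\[
\partial_t\sigma_t=(\mathcal{L}_X+\psi(X)+s)\sigma_t=(P\iota_X+\iota_XP)\sigma_t=P\iota_X\sigma_t .
\]
Because $\chi(X)=0$, the form $\iota_X\sigma_t$ is divisible by $\chi$. Stokes' theorem and \eqref{closed} now give
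\[
\frac{d}{dt}\int_M\sigma_t\wedge v=\pm\int_M\iota_X\sigma_t\wedge P'v=0 .
\]
Together with \eqref{const}, this shows that
\[
\int_M\chi\wedge U_tu\wedge v=e^{-st}Nz^{N-1}.
\]
For fixed $t>0$ the operator $U_t$ is bounded on $L^2$. Comparing the coefficients of $s^a$ and using \eqref{type}, we find a constant $C_t$ such that
\[
\frac{Nt^a}{a!}\leq C_t\sum_{i+j=a}\frac{K^{a+2}}{i!\,j!}=C_tK^2\,\frac{(2K)^a}{a!}\qquad\text{for all }a .
\]
The constant $K$ does not depend on $t$. Taking $t>2K$ and letting $a\to\infty$ gives a contradiction.
\hfill$\square$\\

\par We now prove the theorem. Choose an irreducible component $Z$ of $\V$ of maximal dimension. Its stabilizer $S=\{\tau\in\T:\tau Z=Z\}$ is an algebraic subgroup of $\T$. Define
\[
\Lambda=\{\gamma\in H_1(M,\Z):\tau(\gamma)=1\text{ for all }\tau\in S\}.
\]
An algebraic subgroup of a torus is cut out by the characters that are trivial on it. So $S$ consists exactly of the elements of $\T$ that are trivial on $\Lambda$. Since $\omega$ is pointwise surjective, every $\xi\in\g$ lifts to a vector field $X$ on $M$ with $\omega(X)=\xi$.

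\par To prove (i), let $\eta\neq0$ be a real character, and choose a vector field $Y$ with $\eta(Y)=1$. If all periods of $\eta$ on $\Lambda$ vanish, then $e^{\mu\eta}\in S$ for all real $\mu$. For $e^\psi\in Z$ we then have $H_{\psi+\mu\eta}\neq0$ for all $\mu$, contrary to Lemma \ref{van}.

\par To prove (ii), let $\n=[\g,\g]$. Call a root \emph{primitive} if it is a nonzero weight of $\g$ on $(\n/[\n,\n])_\C$. The algebra $\n$ is nilpotent, so each quotient of its lower central series is a quotient of a tensor power of $\n/[\n,\n]$. Hence every nonzero root is a sum of primitive roots. It therefore suffices to show that $\exp\int_\gamma\chi$ is algebraic when $\gamma\in\Lambda$ and $\chi$ is primitive with ${\rm Re}\,\chi\neq0$.

The algebra $\g$ acts on $\n/[\n,\n]$ by commuting operators. So there is a nonzero linear form $\alpha$ on $\n_\C$ with $\alpha([\xi,\nu])=\chi(\xi)\alpha(\nu)$ for $\xi\in\g_\C$ and $\nu\in\n_\C$. Choose $\xi_0\in\g_\C$ with $\chi(\xi_0)=1$, and extend $\alpha$ to $\g_\C$ by $\alpha(\xi)=\alpha([\xi_0,\xi])$. The Jacobi identity gives
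\[
\alpha([\xi,\xi'])=\chi(\xi)\alpha(\xi')-\chi(\xi')\alpha(\xi).
\]
By the Maurer--Cartan equation, the form $\alpha\circ\omega$, again written $\alpha$, satisfies $d_\chi\alpha=0$. Rescale $\alpha$ so that it takes the value $1$ on some element of $\n$, and let $X$ be a lift of that element. Let $Y$ be a lift of an element of $\g$ on which ${\rm Re}\,\chi=1$. Lemma \ref{shift} applies and shows that
\[
Z\subset\bigcup_{a\in\Z\setminus\{0\}}e^{-a\chi}\,\V .
\]
An irreducible complex variety is not a countable union of proper closed subvarieties. So $e^{a\chi}Z\subset\V$ for a single integer $a\neq0$. Since $\dim Z$ is maximal, $Z'=e^{a\chi}Z$ is an irreducible component of $\V$.

Both $Z$ and $Z'$ are defined over $\overline{\Q}$, because $\V$ is defined over $\Q$. The set $\{\tau\in\T:\tau Z=Z'\}=e^{a\chi}S$ is therefore a nonempty variety over $\overline{\Q}$, and it has a point $\tau_0$ with algebraic coordinates. For $\gamma\in\Lambda$ we conclude that $\left(\exp\int_\gamma\chi\right)^a=\tau_0(\gamma)$ is algebraic.
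\hfill$\square$\\

\par{\bf Remark.} The choice of a component of maximal dimension is what handles Meigniez's examples. There the roots can move continuously in $\V$, and the proof shows that a root with nonzero real part that is primitive can only move along cosets of $S$.

\section{Proof of Propositions \ref{alg} and \ref{psg}}

\par For Proposition \ref{alg}, Molino's theorem reduces the first hypothesis to the second. So assume that $\g=\R T\ltimes_A\R^2$ is the model of a Lie foliation on a closed connected manifold. Let $\eta$ be the character with $\eta(T)=1$. The nonzero roots are $\mu_1\eta$ and $\mu_2\eta$. By Theorem \ref{main}(i), there is $\gamma\in\Lambda$ with $t=\int_\gamma\eta\neq0$. By (ii), $e^{t\mu_1}$ and $e^{t\mu_2}$ are algebraic.

Thus $\mu_2/\mu_1$ is a ratio of two nonzero logarithms of algebraic numbers, and there are countably many of those. By the Gelfond--Schneider theorem \cite{Ba}, such a ratio is either rational or transcendental. For \eqref{fib} the eigenvalues are $(1\pm\sqrt5)/2$, and their ratio is algebraic and irrational.
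\hfill$\square$\\

\par For Proposition \ref{psg} we need a test for compact generation. Criteria of this type are due to Meigniez \cite{Me1}; we prove the case that we use. Let $A={\rm diag}(k_1,\dots,k_m)$ with all $k_j$ real and nonzero, and let $G=\R\ltimes\R^m$ with product $(q,b)(t,x)=(q+t,\,b+e^{qA}x)$. Let $Q\subset\R$ be a finitely generated dense subgroup, and let $B_j\subset\R$ be the additive group generated by $e^{k_jQ}$. Then
\[
\Gamma=Q\ltimes(B_1\times\dots\times B_m)
\]
is dense in $G$. It is generated by a finite symmetric set $F_0$, made of generators of $Q$, the unit vectors $e_j$, and their inverses.

\begin{lem}\label{cg}
Suppose that for some $c>0$ each $B_j$ is generated by the numbers $e^{k_jq}$ with $q\in Q$ and $|q|\leq c$. Then the pseudogroup of $\Gamma$ on $G$ is compactly generated.
\end{lem}

\noindent{\bf Proof.} We use an elementary fact. Finitely many real numbers of modulus at most $C$, with sum $\Sigma$, can be ordered so that all partial sums have modulus at most $|\Sigma|+C$. To see this, pick a term of sign opposite to the current partial sum whenever one is available.

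Use the coordinates $(t,y)$ on $G$, where $y=e^{-tA}x$. An element $q\in Q$ adds $q$ to $t$ and fixes $y$. The element $e_j$ adds $e^{-k_jt}$ to $y_j$ and fixes the other coordinates. Fix a nonempty bounded open set $U$, and let $(t,y),(t',y')\in U$ lie in one orbit. Then $t'-t\in Q$ and $y_j'-y_j\in e^{-k_jt}B_j$. By hypothesis, $y'_j-y_j$ is a finite sum of terms $\pm e^{-k_j(t-q)}$ with $q\in Q$ and $|q|\leq c$.

These terms are uniformly bounded, and we order them so that the partial sums are uniformly bounded. To add one term, move the first coordinate to $t-q$ and apply $\pm e_j$. After treating every $j$, move the first coordinate to $t'$. Each move of the first coordinate is a sum of generators of $Q$ and their inverses, which we also order so that the partial sums are uniformly bounded. This joins the two points by a chain with steps in $F_0$, inside a compact set $U'$ that depends only on $U$.

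Since $\Gamma$ is dense, there is a finite set $\Delta\subset\Gamma$ containing the identity such that the sets $\delta^{-1}U$, $\delta\in\Delta$, cover $U'$. Replace each intermediate point $p$ of the chain by a point $\delta p\in U$. The new chain lies in $U$, and its steps belong to the finite set $\Delta F_0\Delta^{-1}$.
\hfill$\square$\\

\par The group of Proposition \ref{psg} is the case $m=1$, $k_1=1$, where $e^Q$ is generated by $\rho$ and $\rho'=1-\rho$. For $(i,j)\neq(0,0)$ the number $\rho^i(1-\rho)^j$ is a nonconstant rational function of $\rho$ with rational coefficients, so it is transcendental. In particular $Q$ has rank two and is dense. For $r\in e^Q$ we have
\[
r=r\rho+r\rho',\qquad r=\frac{r}{\rho}-\frac{r\rho'}{\rho},
\]
and $\rho<\rho'<1$. If $r>1/\rho$, the terms of the first identity lie in $(1,r\rho']$. If $r<\rho$, the terms of the second lie in $[r\rho'/\rho,1)$. By iteration, $B_1$ is generated by $e^Q\cap[\rho,1/\rho]$, and Lemma \ref{cg} gives compact generation.

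Suppose that the pseudogroup were equivalent to the holonomy pseudogroup of a foliation on a closed manifold. That foliation would have a transverse atlas with values in $GA$ and transition maps in $\Gamma$. It would thus be a Lie foliation with holonomy group contained in $\Gamma$. The Lie algebra of $GA$ has one nonzero root $\chi$, which is real, and $\exp\int_\gamma\chi$ is the dilation factor of $h(\gamma)$. By Theorem \ref{main}, the group $e^Q$ would contain an algebraic number other than $1$. We have seen that it does not.
\hfill$\square$\\

\par The next two examples concern the algebras $\g_k=\R\ltimes_A\R^2$ with $A={\rm diag}(1,k)$ and $k\neq0$.\\

\noindent{\bf Example 1.} This is the classical suspension construction (compare \cite{Ca}, \cite{GR}). Let $\lambda_1,\lambda_2\neq1$ be positive algebraic units. A block sum of companion matrices gives $B\in GL(m,\Z)$ and independent linear forms $\ell_1,\ell_2$ with $\ell_j\circ B=\lambda_j\ell_j$. Let $M$ be the quotient of $\R\times\R^m/\Z^m$ by $(t,x)\sim(t+1,Bx)$. The forms $dt$ and $\alpha_j=\lambda_j^{-t}\ell_j(dx)$ descend to $M$, are pointwise independent, and satisfy
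\[
d\alpha_j=-\log\lambda_j\,dt\wedge\alpha_j .
\]
They define a Lie $\g_k$-foliation with $k=\log\lambda_2/\log\lambda_1$. Together with Proposition \ref{alg}, this shows that the set of $k$ for which $\g_k$ is the model of a Lie foliation on a closed manifold is countable and dense. It contains every nonzero rational number, and it does not contain $\sqrt2$.\\

\noindent{\bf Example 2.} Let $k$ be irrational, let $\lambda=(3+\sqrt5)/2$, and take
\[
Q=\Z\log\lambda+\Z\,k^{-1}\log\lambda .
\]
Both $e^Q$ and $e^{kQ}$ contain $\lambda$, and every power of $\lambda$ lies in $\Z+\Z\lambda$. So the hypothesis of Lemma \ref{cg} holds, and the group of $\g_k$ has a dense subgroup with compactly generated pseudogroup. Thus compact generation cannot detect the obstruction in Proposition \ref{alg}.

\section{Remarks about the mean curvature class}\label{mean}

\par A foliation is \emph{taut} if its leaves are minimal for some metric. For a Riemannian foliation on a closed manifold, the class $[\kappa_b]\in H^1(M,\R)$ is independent of the bundle-like metric and vanishes exactly when the foliation is taut \cite{Al1}. Nozawa \cite{No2} proved that this class varies continuously in smooth families of Riemannian foliations. He deduced that tautness is invariant under deformations when $\pi_1M$ is polycyclic or the leaves have polynomial growth. For solvable Lie foliations, Theorem \ref{main} removes these hypotheses.

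\begin{pro}
Consider a smooth family of Lie $\g_t$-foliations, $t\in[0,1]$, on a closed connected manifold, with every $\g_t$ solvable. If one of them is taut, then all of them are.
\end{pro}

\noindent{\bf Proof.} By \cite{Al2}, the class $[\kappa_b]$ is a fixed nonzero multiple of the class $\zeta$ given by $\log|\det|$ of the monodromy of Molino's central sheaf. For a Lie foliation this monodromy is ${\rm Ad}\,h(\gamma)$, restricted to the Lie algebra of the closure of $\Gamma$. By the Jordan--H\"older theorem, $\zeta$ is the sum of the real parts of some of the roots. In particular it is the class of a real character.

Let $\zeta_t$ be this class for the parameter $t$, and let $\gamma\in\Lambda$. The function $t\mapsto\exp\zeta_t(\gamma)$ is continuous by \cite{No2}. It takes algebraic values by Theorem \ref{main}(ii), so it is constant. If one $\zeta_t$ is zero, then every $\zeta_t$ vanishes on $\Lambda$. By Theorem \ref{main}(i), every $\zeta_t$ is then zero.
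\hfill$\square$\\

\par Our results settle (A) and (B), but they do not list all realizable algebras or groups. Theorem \ref{main} produces algebraic numbers, whereas Example 1 needs algebraic units, so we do not decide whether $\g_k$ occurs for $k=\log3/\log2$. Lemma \ref{shift} also says nothing about purely imaginary roots, since the estimate \eqref{type} uses ${\rm Re}\,\chi\neq0$.

\end{document}
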